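\documentclass[letterpaper]{article}

\usepackage{amsmath,amssymb,amsthm}
\usepackage[letterpaper,margin=1in]{geometry}
\usepackage{microtype}
\usepackage{lmodern}
\usepackage{enumitem}
\usepackage{float}
\floatstyle{ruled}
\newfloat{algorithm}{htbp}{loa}
\floatname{algorithm}{Algorithm}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}

\DeclareMathOperator{\poly}{poly}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\vol}{vol}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf 1}
\newcommand{\proc}[1]{\mbox{\textnormal{\scshape #1}}}

\title{Fully Dynamic Spectral Sparsifiers of Linear Size}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We maintain a $(1\pm\eps)$-spectral sparsifier with $O(n/\eps^2)$ edges
for an $n$-vertex graph under edge insertions and deletions. For weights
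in $[1,W]$ and an oblivious adversary, the amortized update time is
\[
 \poly\bigl(\log(nW),1/\eps\bigr).
\]
The number of edges is optimal. Earlier algorithms with polylogarithmic
update time exceed it by polylogarithmic factors, even for cuts. The
main step is a deterministic local repair, after deletions, of an
arbitrary sparsifier of a low-degree expander. We return to the original
weights near the deleted edges and pass to the sparsifier's weights
through a cutoff function. The cutoff creates a new error, which we pay
for by extending the cutoff. The energy available to each extension is a
quarter of that available to the previous one. Each extension is
computed by sign descent with a fixed step length, so its energy bounds
the number of vertices it touches. The certificates of the extensions
lie in a convex cone and can be added. As a result the repair loses only
an absolute constant factor in accuracy, even when the expansion is small.
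\end{abstract}

\section{Introduction}\label{sec:introduction}

The Laplacian $L_G$ of an undirected graph with positive weights $w_e$
assigns to each real function $f$ on the vertices the energy
\[
 f^\top L_G f=\sum_{e=uv} w_e\bigl(f(u)-f(v)\bigr)^2 .
\]
Every graph on $n$ vertices has a reweighted subgraph with $O(n/\eps^2)$
edges that preserves all energies within a factor $1\pm\eps$~\cite{BSS}.
We show that a subgraph of this size can be kept up to date in
polylogarithmic time as the graph changes.

\begin{theorem}\label{thm:main}
Let $0<\eps<1$. Let $G$ be an initially empty graph on $n$ vertices that
undergoes $t\le\poly(n)$ insertions and deletions of edges with weights
in $[1,W]$, chosen in advance. A randomized algorithm explicitly
maintains a reweighted subgraph $H$ of $G$. With high probability, after
every update $H$ has $O(n/\eps^2)$ edges and satisfies
$(1-\eps)L_G\preceq L_H\preceq(1+\eps)L_G$, and the total time is
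\[
 (n+t)\cdot\poly\bigl(\log(nW),1/\eps\bigr).
\]
\end{theorem}

The constant in the edge count is absolute. The updates must be chosen
in advance only because we first reduce the average degree to a
polylogarithm with the algorithm of Abraham et al.~\cite{ADKKP}. The new
part has no such restriction.

\begin{theorem}\label{thm:sparse}
If $G$ never has more than $Dn$ edges, for a given integer $D\ge1$, then
the guarantees on $H$ in Theorem~\ref{thm:main} hold against an adaptive
adversary who sees all past random choices. The total time is
$(n+t)\cdot\poly(D,\log(nW),1/\eps)$.
\end{theorem}

\paragraph{Repairing between rebuilds.}
Suppose the average degree is polylogarithmic. We can then afford to
compute a new sparsifier every $n/Q$ updates, for any polylogarithmic
$Q$. Between rebuilds each update may add $Q$ edges to $H$. An inserted
edge is simply copied to $H$.

Deletions cause two difficulties. The error $X=L_H-L_G$ is small relative
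to the old energy, which may far exceed the new one. Moreover, $X$ is
small because of cancellation among edges, and removing edges can destroy
that cancellation. A typical vertex has only $O(1/\eps^2)$ edges in $H$
and can lose them all while keeping most of its edges in $G$.

Expander decomposition and pruning~\cite{SW} let us absorb an additive
error $\lambda\|f\|_2^2$, where weighted degrees are scaled to be at most
one and $\lambda$ is inverse polylogarithmic. Computing the initial
sparsifier with accuracy $\eps\lambda$, however, would multiply its size
by $\lambda^{-2}$. We need a repair in which $\lambda$ affects the cost
of an update and does not affect the relative error.

\paragraph{Cutting off the error.}
Write $L=L_G$ and let $w_e+x_e$ be the weights of $H$. Given a
\emph{cutoff} $\chi:V\to[0,1]$, we assign to $e=uv$ the weight
$w_e+\chi(u)\chi(v)x_e$. Where $\chi=1$ this is the weight in the
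sparsifier. If $\chi$ vanishes at an endpoint of $e$, it is the original
weight, and $e$ can be removed from both graphs without changing their
difference. The new error on $f$ equals
\[
 (\chi f)^\top X(\chi f)-\sum_u \chi(u)f(u)^2\,(X\chi)(u).
\]
We take $\chi=(1-h)_+^2$ for a \emph{height} $h\ge0$ such that $Lh$ is
nearly nonnegative. Multiplication by $\chi$ then hardly increases
energy, which controls the first term. For the second term we write
$X\chi$ as a multiple of $L\varphi$. A Hardy inequality controls it
provided the squared gradient of the potential $\varphi$ is at most about
$h\cdot Lh$ at every vertex.

\paragraph{Why the repair stays small.}
This requirement is circular. Raising $h$ to pay for $\varphi$ changes
$\chi$, and therefore changes $\varphi$. We resolve it by iteration. An
increment of $h$ with energy $\mathcal E$ changes $\chi$ by a function of
energy $O(\mathcal E)$. If we allow the repaired error to exceed the
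initial error by a large enough constant factor, the resulting increment
of $\varphi$ can be paid for by an increment of $h$ with energy
$\mathcal E/4$. Thus $k$ deletions start a geometric series of total
energy $O(k)$. The condition $\|a\|_2^2\le bc$ with $b,c\ge0$ defines a
convex cone, so the inequalities for the increments add up to the
inequality we need. No constant factor is lost in adding them.

\paragraph{Computing the increments by sign descent.}
An exact solution of a Laplacian system may be nonzero everywhere. We
replace it using the principle behind Vaughn's static
algorithm~\cite{Vaughn}. That algorithm decreases a smooth penalty minus
a linear reward by steps of fixed length, following the signs of the
negative gradient. A lower bound on the objective limits the number of
steps, and the objective being nonpositive at the end limits the penalty.
We apply this argument to vertex functions, one coordinate at a time. In
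our setting the lower bound is proportional to the number of deletions.
The limit on the number of steps then bounds both the update time and the
number of restored edges. The limit on the penalty has an absolute
constant, independent of the step length, as the geometric series requires.

\paragraph{Comparison with prior work.}
The size $O(n/\eps^2)$ of Batson, Spielman, and Srivastava~\cite{BSS} is
optimal even for cuts when $\eps\ge n^{-1/2}$~\cite{ACKQWZ}. It is
attained in nearly linear time by Lee and Sun~\cite{LS}, by Jambulapati,
Reis, and Tian~\cite{JRT}, and by Vaughn~\cite{Vaughn}. These algorithms
are static. Abraham et al.~\cite{ADKKP} gave fully dynamic spectral
sparsifiers with polylogarithmic amortized update time and
$n\poly(\log(nW),1/\eps)$ edges. Applying a static algorithm to their
output after each update gives linear size, at a cost of
$n\poly(\log(nW),1/\eps)$ per update. Later work addresses adaptive
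adversaries and worst-case time~\cite{BBGNSSS,Adaptive} and streams of
insertions~\cite{GKGZZ}. We know of no earlier fully dynamic algorithm
with $O(n)$ edges and polylogarithmic update time, even for the cuts of
an unweighted graph and constant $\eps$. Theorem~\ref{thm:sparse} can be
applied to the output of any dynamic spectral sparsifier of nearly linear
size, and it preserves robustness to adaptive updates. Our time bounds
are amortized, and we have not optimized their exponents.

Several ingredients are borrowed. Expander pruning was used for dynamic
sparsification by Bernstein et al.~\cite{BBGNSSS}. The formula for the new
error and the Hardy inequality are forms of the ground state transform;
see~\cite{KPP}. Controlling a signed potential through the squared
gradient of its inverse Laplacian follows Maz'ya and Verbitsky~\cite{MV},
and the geometric series is modeled on the iteration of Rubio de
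Francia~\cite{RdF}. Our descents are also related to the local push
method of Andersen, Chung, and Lang~\cite{ACL}. We use the binary batching
of Bentley and Saxe~\cite{BS}, contraction of heavy edges as
in~\cite{ST}, and a tree partition as in~\cite{Fre}.

\section{Preliminaries}\label{sec:preliminaries}

We count operations on real numbers at unit cost. High probability means
probability at least $1-n^{-c}$ for any desired constant $c$. Auxiliary
graphs may have parallel edges. Products and inequalities of vertex
functions are taken pointwise, and $a_+=\max\{a,0\}$. For a symmetric
matrix $Y$ write $Y[f]=f^\top Yf$.

For real edge coefficients $x$, let $L_x$ be the symmetric matrix with
\[
 (L_xf)(u)=\sum_{e=uv}x_e\bigl(f(u)-f(v)\bigr),
\]
where the sum is over the edges at $u$. Thus $L_x\one=0$, and $L=L_w$ is
the Laplacian. For $A\subseteq V$, let $L_A$ be the Laplacian of the
edges with both endpoints in $A$, and put
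$\|f\|_A^2=\sum_{u\in A}f(u)^2$. The squared gradient of $f$ at $u$ is
\[
 \Gamma f(u)=\sum_{e=uv}w_e\bigl(f(u)-f(v)\bigr)^2,
 \qquad\text{so that}\qquad \|\Gamma f\|_1=2L[f].
\]
If $-\rho L\preceq X\preceq\rho L$, then
$4|f^\top Xy|=|X[f+y]-X[f-y]|\le2\rho(L[f]+L[y])$. Rescaling $f$ and $y$
by reciprocal factors gives
\begin{equation}\label{eq:bilinear}
 (f^\top Xy)^2\le\rho^2L[f]\,L[y].
\end{equation}

\paragraph{The ground state transform.}
For vertex functions $p,f$ and any two vertices $u,v$, expanding gives
\begin{align*}
 p(u)p(v)\bigl(f(u)-f(v)\bigr)^2
 &=\bigl(p(u)f(u)-p(v)f(v)\bigr)^2\\
 &\qquad-\bigl(p(u)-p(v)\bigr)\bigl(p(u)f(u)^2-p(v)f(v)^2\bigr).
\end{align*}
Summing over the edges with coefficients $x_e$, we obtain
\begin{equation}\label{eq:ground}
 \sum_{e=uv}x_e\,p(u)p(v)\bigl(f(u)-f(v)\bigr)^2
 =L_x[pf]-\langle pf^2,L_xp\rangle .
\end{equation}
If $x=w$ and $p>0$, the left side is nonnegative. Taking $f=g/p$ gives
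the Hardy inequality
\begin{equation}\label{eq:hardy}
 \sum_u g(u)^2\,\frac{(Lp)(u)}{p(u)}\le L[g]\qquad\text{for all }g.
\end{equation}

\section{Pruning a sparsifier}\label{sec:pruning}

In this section $G$ is a fixed graph on $N\ge2$ vertices. Each vertex
meets at most $\Delta$ edges, of total weight at most one. We are given
an error matrix $X=L_x$ on the edges of $G$ and must remove the error
from all edges that meet a growing set of vertices.

\begin{theorem}[Sparsifier pruning]\label{thm:pruning}
Suppose $-\rho L\preceq X\preceq\rho L$ with $\rho>0$. Let
$0<\lambda\le1$ and $\ell=\log_2(2N/\lambda)$. A deterministic algorithm
receives distinct vertices one at a time and maintains $\chi:V\to[0,1]$.
If $T$ is the set received so far, then $\chi=0$ on $T$, and $\chi=1$ at
all but $O(|T|\lambda^{-3}\ell^4)$ vertices. With $A=\{u:\chi(u)>0\}$,
every $f$ satisfies
\begin{equation}\label{eq:pruned}
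 \Bigl|\sum_{e=uv}x_e\,\chi(u)\chi(v)\bigl(f(u)-f(v)\bigr)^2\Bigr|
 \le100\rho\,\bigl(L_A[f]+4\lambda\|f\|_A^2\bigr).
\end{equation}
The total time is $O(N+|T|\Delta\lambda^{-3}\ell^5)$.
\end{theorem}

\paragraph{The certificate.}
Put $K=L+\lambda I$. The algorithm stores a height $h\ge0$, initially
zero, and sets $\chi=(1-h)_+^2$. Thus $A=\{u:h(u)<1\}$. The first lemma
reduces \eqref{eq:pruned} to two conditions at each vertex.

\begin{lemma}\label{lem:certificate}
Suppose $h\ge0$, $\chi=(1-h)_+^2$, and some $\varphi:V\to\R$ satisfies
\begin{equation}\label{eq:certificate}
 \Gamma\varphi\le(h+\lambda)(Kh+\lambda),\qquad
 \Bigl\|L\varphi-\frac{X(\one-\chi)}{32\rho}\Bigr\|_\infty\le\lambda .
\end{equation}
Then \eqref{eq:pruned} holds for every $f$.
\end{lemma}

The second lemma bounds the change in the cutoff when the height rises.
Its right side does not involve the old height, so new deletions never
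pay for earlier ones.

\begin{lemma}\label{lem:drop}
Suppose $h,\omega\ge0$ and $Kh\ge-\lambda$. Then
$y=(1-h)_+^2-(1-h-\omega)_+^2$ satisfies $L[y]\le32K[\omega]$.
\end{lemma}

We prove both lemmas in Section~\ref{sec:energy}.

\paragraph{The increments.}
Fix the step length
\[
 \theta=\frac{\lambda}{C\ell^2}
\]
for a large absolute constant $C$. We build $\varphi$ and $h$ from the
outputs of two procedures, given in Section~\ref{sec:descents}.

\begin{lemma}\label{lem:descents}
There are deterministic procedures with the following properties.
\begin{enumerate}[label=\textup{(\alph*)},leftmargin=2.2em,itemsep=2pt]
\item Suppose $\beta\ge0$ and $\langle b,f\rangle^2\le\beta L[f]$ for all
$f$. In at most $\beta/\theta^2$ steps, \proc{Route}$(b)$ returns $\psi$
with
\[
 \|L\psi-b\|_\infty\le\theta,\qquad L[\psi]\le4\beta .
\]
\item Suppose $\mu\ge0$. In at most $\|\mu\|_1/(\lambda\theta^2)$ steps,
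\proc{Lift}$(\mu)$ returns a function $\omega$, whose values are
nonnegative integer multiples of $\theta$, with
\begin{equation}\label{eq:lift}
 \mu\le(\omega+\theta)(K\omega+2\theta),\qquad K[\omega]\le\|\mu\|_1 .
\end{equation}
In particular, $K\omega\ge-2\theta$.
\end{enumerate}
Both start from the zero function. A step changes one coordinate and
takes $O(\Delta)$ time. The remaining time is linear in the number of
nonzero entries of the input.
\end{lemma}

\paragraph{Adding a batch.}
Algorithm~\ref{alg:extend} makes the cutoff vanish on a set $B$ of
vertices. Each round raises the height, computes a potential for the
error that this creates, and asks the next round to pay for the gradient
of that potential.

\begin{algorithm}[htbp]
\caption{\proc{Extend}$(B)$}\label{alg:extend}
\begin{enumerate}[leftmargin=2.4em,itemsep=2pt,topsep=3pt]
\item Set $\mu\gets8\cdot\one_B$.
\item Set $\omega\gets\proc{Lift}(\mu)$. If $\omega=0$, stop.
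\item Set $y\gets(1-h)_+^2-(1-h-\omega)_+^2$, and then $h\gets h+\omega$.
\item Set $\psi\gets\proc{Route}\bigl(Xy/(32\rho)\bigr)$ and
$\mu\gets\Gamma\psi$. Return to line 2.
\end{enumerate}
\end{algorithm}

Since $\omega\ge0$ and the diagonal entries of $K$ are at most two, we
have $K\omega\le2\omega$. In the first round \eqref{eq:lift} therefore
gives $8\le2(\omega(u)+\theta)^2$ for $u\in B$. Hence
$\omega(u)\ge2-\theta\ge1$, and the cutoff vanishes on $B$ from then on.

\paragraph{Keeping few batches.}
Each round leaves residuals of order $\theta$, so we limit the number of
rounds that contribute to $h$. Divide $T$, in order of arrival, into
batches whose sizes are the powers of two in the binary expansion of
$|T|$, largest first. We keep $h$ equal to the result of running
\proc{Extend} on these \emph{current batches} in order, starting from
zero. When a vertex arrives and $2^a$ is the largest power of two
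dividing the new $|T|$, we undo the last $a$ batches from a log of their
changes. We then call \proc{Extend} on the last $2^a$ vertices. There are
at most $\ell$ current batches, and over time each vertex belongs to at
most $\ell$ batches.

\paragraph{Progress in one round.}
Suppose $Kh\ge-\lambda$ at the start of a round. By \eqref{eq:bilinear}
and Lemma~\ref{lem:drop}, the input of \proc{Route} satisfies its
hypothesis with
\[
 \beta=\frac{L[y]}{32^2}\le\frac{K[\omega]}{32}\le\frac{\|\mu\|_1}{32}.
\]
The next input of \proc{Lift} consequently has total mass
\begin{equation}\label{eq:contraction}
 \|\Gamma\psi\|_1=2L[\psi]\le8\beta\le\|\mu\|_1/4 .
\end{equation}
As long as this applies, round $j$ has
$K[\omega]\le\|\mu\|_1\le8|B|\,4^{1-j}$. A nonzero output of \proc{Lift}
has $K[\omega]\ge\lambda\theta^2$. Thus a batch calls \proc{Lift} at most
\[
 r=2+\log_4\frac{8N}{\lambda\theta^2}=O(\ell+\log C)
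\]
times. Choose $C$ so large that $2\ell r\theta\le\lambda$.

The hypothesis $Kh\ge-\lambda$ now follows by induction on the rounds. If
it held in all earlier rounds, then $h$ is a sum of at most $\ell r$
outputs of \proc{Lift}. Each has $K\omega\ge-2\theta$, so
$Kh\ge-2\ell r\theta\ge-\lambda$.

\paragraph{Adding the certificates.}
Let $\omega_1,\ldots,\omega_S$ be all outputs of \proc{Lift} in the
current batches, including the final zero output of each batch. Then
$h=\sum_i\omega_i$ and $2S\theta\le\lambda$. Let $\psi_i=0$ if $\omega_i$
is the first output in its batch. Otherwise let $\psi_i$ be the output of
\proc{Route} just before it. Every output of \proc{Route} in the current
batches appears exactly once in this list, and \eqref{eq:lift} gives
\[
 \Gamma\psi_i\le(\omega_i+\theta)(K\omega_i+2\theta)
\]
with both factors nonnegative. Put $\varphi=\sum_i\psi_i$. At each vertex
$u$ the map $f\mapsto\sqrt{\Gamma f(u)}$ is a seminorm. The triangle
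inequality and Cauchy--Schwarz therefore give, pointwise,
\[
 \sqrt{\Gamma\varphi}
 \le\sum_i\sqrt{(\omega_i+\theta)(K\omega_i+2\theta)}
 \le\sqrt{(h+S\theta)(Kh+2S\theta)}
 \le\sqrt{(h+\lambda)(Kh+\lambda)} .
\]
This is the first condition in \eqref{eq:certificate}. The functions $y$
computed in the current batches telescope to $\one-\chi$. Each call to
\proc{Route} leaves a residual of at most $\theta$ at each vertex, which
gives the second condition. Lemma~\ref{lem:certificate} now yields
\eqref{eq:pruned}.

\paragraph{Support and work.}
By \eqref{eq:contraction} and Lemma~\ref{lem:descents}, all calls in a
batch $B$ together take
\[
 O\bigl(|B|/(\lambda\theta^2)\bigr)=O(|B|\lambda^{-3}\ell^4)
\]
steps. This also bounds the total size of the supports of their outputs.
Summing over the current batches bounds the support of $h$, and $\chi=1$
outside it. The function $y$ vanishes outside the support of $\omega$. We
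compute $Xy$ and $\Gamma\psi$ by scanning the edges at the supports of
$y$ and $\psi$. All functions are stored in arrays that are initialized
once and cleared using lists of their changed entries. A batch thus takes
$O(|B|\Delta\lambda^{-3}\ell^4)$ time to run and to undo. The sizes of all
batches ever run sum to at most $\ell|T|$. This proves
Theorem~\ref{thm:pruning}, given the three lemmas.

\subsection{Two sign descents}\label{sec:descents}

\begin{proof}[Proof of Lemma~\ref{lem:descents}]
For \proc{Route}, consider
\[
 F(\psi)=\tfrac12L[\psi]-\langle b,\psi\rangle,\qquad
 \partial_uF(\psi)=(L\psi-b)(u).
\]
Start at $\psi=0$. While some vertex has $|\partial_uF(\psi)|>\theta$,
subtract $\theta\sgn\partial_uF(\psi)$ from $\psi(u)$. The diagonal
entries of $L$ are at most one, so a step changes $F$ by at most
$-\theta^2+\theta^2/2=-\theta^2/2$. We have $F(0)=0$ and
\[
 F(\psi)\ge\tfrac12L[\psi]-\sqrt{\beta L[\psi]}\ge-\beta/2 .
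\]
Hence the descent stops within $\beta/\theta^2$ steps, and then
$\|L\psi-b\|_\infty\le\theta$. At that point $F(\psi)\le0$, so the first
inequality in the last display gives $L[\psi]\le4\beta$.

For \proc{Lift}, the corresponding objective is
$\frac12K[\omega]-\sum_u\mu(u)\log\omega(u)$, with partial derivatives
$(K\omega)(u)-\mu(u)/\omega(u)$. We step upward only when the derivative
is sure to be negative at the end of the step. Precisely, start at
$\omega=0$, and while some vertex satisfies
\begin{equation}\label{eq:lift-rule}
 \bigl(\omega(u)+\theta\bigr)\bigl((K\omega)(u)+2\theta\bigr)<\mu(u),
\end{equation}
add $\theta$ to $\omega(u)$. We claim that
$\omega(u)(K\omega)(u)\le\mu(u)$ for all $u$ at all times. This is true
initially. A step at $u$ raises $(K\omega)(u)$ by at most $2\theta$, so
\eqref{eq:lift-rule} gives the claim at $u$ after the step. At any other
vertex $v$, the step leaves $\omega(v)\ge0$ unchanged and does not
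increase $(K\omega)(v)$. Summing the claim over the vertices gives
$K[\omega]\le\|\mu\|_1$. Since $\omega/\theta$ has nonnegative integer
values, the number of steps taken is
\[
 \sum_u\frac{\omega(u)}\theta\le\frac{\|\omega\|_2^2}{\theta^2}
 \le\frac{K[\omega]}{\lambda\theta^2}
 \le\frac{\|\mu\|_1}{\lambda\theta^2}.
\]
So the procedure stops. No vertex then satisfies \eqref{eq:lift-rule},
which is the first inequality in \eqref{eq:lift}.

In both procedures we keep a list of the vertices at which a step is
allowed. Initially these lie in the support of the input. A step changes
$L\psi$ or $K\omega$ only at one vertex and its neighbors, so the list
can be updated in $O(\Delta)$ time.
\end{proof}

\subsection{Energy bounds for the cutoff}\label{sec:energy}

Suppose $h\ge0$ and $Kh\ge-\lambda$. This is assumed in
Lemma~\ref{lem:drop}, and in Lemma~\ref{lem:certificate} it follows from
$\Gamma\varphi\ge0$. Put $\eta=(1-h)_+$, so that $\chi=\eta^2$. For
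$u\in A$ and any $v$ we have $\eta(u)-\eta(v)\le h(v)-h(u)$, and hence
\[
 (L\eta)(u)\le-(Lh)(u)=\lambda h(u)-(Kh)(u)\le2\lambda .
\]
For $u\notin A$ we have $\eta(u)=0$ and $(L\eta)(u)\le0$. Thus
$L\eta\le2\lambda$ everywhere. Since $0\le\eta\le1$ and $\eta$ vanishes
outside $A$, identity \eqref{eq:ground} with $x=w$ and $p=\eta$ gives
\begin{equation}\label{eq:multiply}
 L[\eta f]\le L_A[f]+2\lambda\|f\|_A^2\qquad\text{for all }f.
\end{equation}

\begin{proof}[Proof of Lemma~\ref{lem:certificate}]
Let $g=\eta f$ and $q=Kh+\lambda\ge0$. On $A$ we have $Lh\ge q-2\lambda$
and $1\le1+h\le2$, while $g$ vanishes outside $A$. Applying
\eqref{eq:hardy} with $p=1+h$ gives
\[
 \tfrac12\langle g^2,q\rangle-2\lambda\|g\|_2^2\le L[g].
\]
The first condition in \eqref{eq:certificate} gives $\Gamma\varphi\le2q$
on $A$, so
$\langle g^2,\Gamma\varphi\rangle\le4L[g]+8\lambda\|g\|_2^2$. Now
\[
 \langle g^2,L\varphi\rangle
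 =\sum_{e=uv}w_e\bigl(\varphi(u)-\varphi(v)\bigr)
   \bigl(g(u)-g(v)\bigr)\bigl(g(u)+g(v)\bigr).
\]
Split the last factor between the two endpoints. Cauchy--Schwarz, first
over the edges at each vertex and then over the vertices, gives
\begin{align*}
 |\langle g^2,L\varphi\rangle|
 &\le\sum_u|g(u)|\sqrt{\Gamma\varphi(u)\,\Gamma g(u)}
 \le\sqrt{\langle g^2,\Gamma\varphi\rangle\cdot2L[g]}\\
 &\le\sqrt{8L[g]\bigl(L[g]+2\lambda\|g\|_2^2\bigr)}
 \le3\bigl(L[g]+\lambda\|g\|_2^2\bigr).
\end{align*}
Since $X\one=0$, the second condition in \eqref{eq:certificate} implies
\[
 |\langle g^2,X\chi\rangle|\le32\rho\bigl(3L[g]+4\lambda\|g\|_2^2\bigr).
\]
By \eqref{eq:ground} with $p=\chi$, the sum in \eqref{eq:pruned} equals
$X[\eta g]-\langle g^2,X\chi\rangle$. By \eqref{eq:multiply},
\[
 |X[\eta g]|\le\rho L[\eta g]\le\rho\bigl(L[g]+2\lambda\|g\|_2^2\bigr).
\]
The sum therefore has absolute value at most
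$\rho(97L[g]+130\lambda\|g\|_2^2)$. Using \eqref{eq:multiply} once more,
together with $\|g\|_2\le\|f\|_A$, we bound this by
$\rho(97L_A[f]+324\lambda\|f\|_A^2)$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:drop}]
Take $p=2-\eta^2$, which has values in $[1,2]$. From
\[
 \eta(v)^2-\eta(u)^2
 =\bigl(\eta(u)-\eta(v)\bigr)^2-2\eta(u)\bigl(\eta(u)-\eta(v)\bigr)
\]
we get $Lp=\Gamma\eta-2\eta L\eta\ge\Gamma\eta-4\lambda$. Hence
$Lp/p\ge\Gamma\eta/2-4\lambda$, and \eqref{eq:hardy} gives
\begin{equation}\label{eq:gradient}
 \langle\omega^2,\Gamma\eta\rangle\le2L[\omega]+8\lambda\|\omega\|_2^2 .
\end{equation}
Since $\omega\ge0$, we have $y=\eta^2-(\eta-\omega)_+^2$. For
$0\le a\le1$ and $b\ge0$, the function $a^2-(a-b)_+^2$ has derivative
$2\min\{a,b\}\in[0,2b]$ in $a$ and derivative $2(a-b)_+\in[0,2]$ in $b$.
To compare its values at $u$ and $v$, change $a$ while $b$ has the
smaller of its two values. This gives
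\[
 |y(u)-y(v)|\le2|\omega(u)-\omega(v)|
   +2\min\{\omega(u),\omega(v)\}\,|\eta(u)-\eta(v)| .
\]
Square, use $2\min\{\omega(u),\omega(v)\}^2\le\omega(u)^2+\omega(v)^2$,
and sum over the edges. By \eqref{eq:gradient},
\[
 L[y]\le8L[\omega]+4\langle\omega^2,\Gamma\eta\rangle
 \le16L[\omega]+32\lambda\|\omega\|_2^2\le32K[\omega].\qedhere
\]
\end{proof}

\section{Removing the additive error}\label{sec:expanders}

We next turn \eqref{eq:pruned} into a relative bound. Let $G$ be a fixed
graph on $N$ vertices whose edges are \emph{marked} one at a time, and
let $M$ be the set marked so far. A \emph{repair scheme} with accuracy
$\eps\in(0,1)$ and overhead $Q\ge1$ maintains weights $w'_e\ge0$ such that
$w'_e=w_e$ for $e\in M$ and
\begin{equation}\label{eq:scheme}
 \bigl|L_{w'}[f]-L_w[f]\bigr|\le\eps L_{G-M}[f]\qquad\text{for all }f.
\end{equation}
At most $O(N/\eps^2)+Q|M|$ of the weights $w'_e$ may be nonzero, with an
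absolute implied constant. The total time, including initialization, must
be at most $Q(N+|M|)$. Only the initialization may use randomness. It
must succeed with high probability, and on success these guarantees must
hold for every sequence of marks.

\begin{lemma}\label{lem:bounded}
If every vertex of $G$ meets at most $\Delta$ edges and all weights lie
in $[1,R]$, then $G$ has a repair scheme with accuracy $\eps$ and overhead
$\poly(\Delta,R,\log N,1/\eps)$.
\end{lemma}

\paragraph{Results used.}
In an unweighted graph, $\vol S$ is the sum of the degrees in $S$. The
graph is an \emph{$\alpha$-expander} if at least
$\alpha\min\{\vol S,\vol(V\setminus S)\}$ edges leave every set $S$. We
use the following four results.
\begin{enumerate}[label=(\roman*),leftmargin=2.4em,itemsep=2pt]
\item \emph{Static sparsification}~\cite[Theorem~1]{Vaughn}; see also
\cite{LS,JRT}. A $(1\pm\rho)$-spectral sparsifier of a graph with $N$
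vertices and $m$ edges, consisting of $O(N/\rho^2)$ reweighted edges of
that graph, can be computed with high probability in time
$(N+m)\poly(\log N,1/\rho)$.
\item \emph{Expander decomposition}~\cite[Theorem~1.2]{SW}. In time
$O(\alpha^{-1}m\log^4m)$, with high probability, one can partition the
vertices of an unweighted graph with $m$ edges into sets that induce
$\alpha$-expanders, with $O(\alpha m\log^3m)$ edges between different sets.
\item \emph{Expander pruning}~\cite[Theorem~1.3]{SW}. Suppose an
$\alpha$-expander with $m$ edges undergoes at most $\alpha m/10$ online
edge deletions. A deterministic algorithm maintains a growing vertex set
$P$. After $k$ deletions it has spent $O(k\alpha^{-2}\log m)$ time and
$|P|=O(k/\alpha)$. For every partition of $V\setminus P$ into $S$ and
$S'$, at least $(\alpha/6)\min\{\vol S,\vol S'\}$ undeleted edges join $S$
to $S'$, where volumes count all undeleted edges.
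\item \emph{Cheeger's inequality}; see~\cite{Mohar}. Suppose an unweighted
graph on $U$ has degrees at most $\Delta$, and at least $a|S|$ edges leave
every $S$ with $|S|\le|U|/2$. Then every $f$ with mean zero on $U$ has
energy at least $\frac{a^2}{2\Delta}\|f\|_U^2$.
\end{enumerate}
If an input of (i) or (ii) is small, we pad it with a disjoint matching on
$2N$ vertices, so that the failure probability is polynomially small in $N$.

\paragraph{Initialization.}
Divide all weights by $\Delta R$. Weighted degrees are then at most one,
and each weight is at least $1/(\Delta R)$. Apply (ii) to the underlying
simple unweighted graph with
\[
 \alpha=\frac{c}{\Delta^2\log^3(2N\Delta)}
\]
for a small absolute constant $c$, and call the resulting sets
\emph{clusters}. Each edge of the simple graph represents at most
$\Delta$ edges of $G$, so at most $N$ edges of $G$ join different
clusters. These keep their weights permanently.

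Let $G_1$ consist of the remaining edges. Apply (i) to $G_1$ with
$\rho=\eps/200$ and write the resulting weights as $w_e+x_e$. Start the
algorithm of Theorem~\ref{thm:pruning} on $G_1$ and $x$ with
\[
 \lambda=\frac{\alpha^2}{288\Delta^2R}.
\]
For each edge $e=uv$ of $G_1$ we maintain $w'_e=w_e+\chi(u)\chi(v)x_e$.
This is a convex combination of $w_e$ and $w_e+x_e$, so it is nonnegative.

\paragraph{Marking an edge.}
Marking an edge between clusters requires no action. When an edge inside
a cluster is marked, add its endpoints to $T$. Delete the corresponding
edge from the simple graph of the cluster, if it is still present, and
add to $T$ all vertices pruned by (iii). If the number $k$ of deletions in
a cluster exceeds the limit in (iii), add the whole cluster to $T$
instead. Such a cluster has $O(k/\alpha)$ edges. We may assume that
isolated vertices of $G_1$ form their own clusters, so it also has
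$O(k/\alpha)$ vertices. Thus $|T|=O(|M|/\alpha)$.

Since $\chi$ vanishes on $T$, marked edges have $w'_e=w_e$. An edge of
$G_1$ with $w'_e\ne0$ either belongs to the initial sparsifier or meets a
vertex with $\chi\ne1$. Theorem~\ref{thm:pruning} therefore gives the
size and time bounds in Lemma~\ref{lem:bounded}.

\paragraph{The relative error.}
Consider a cluster that meets $A=\{\chi>0\}$ and has at least two
vertices. Let $U$ consist of its unpruned vertices that still have an edge
in its simple graph. A vertex of $A$ is unpruned and meets no marked edge
of $G_1$, so $U$ contains all vertices of $A$ in this cluster. By (iii),
the undeleted edges inside $U$ satisfy the hypothesis of (iv) with
$a=\alpha/6$.

Given $f$, subtract a constant on the cluster so that $f$ has mean zero on
$U$. On clusters with one vertex, subtract the value of $f$. These changes
do not affect differences across edges of $G_1$. Each undeleted edge of a
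cluster's simple graph represents an unmarked edge of weight at least
$1/(\Delta R)$. Summing (iv) over the clusters therefore gives
\[
 4\lambda\|f\|_A^2
 \le4\lambda\cdot\frac{72\Delta}{\alpha^2}\cdot\Delta R\cdot L_{G_1-M}[f]
 =L_{G_1-M}[f].
\]
No marked edge of $G_1$ has both endpoints in $A$, so the term $L_A[f]$ in
\eqref{eq:pruned} is also at most $L_{G_1-M}[f]$. The error is at most
$200\rho L_{G_1-M}[f]=\eps L_{G_1-M}[f]$. Both the error and this bound
are the same for the original $f$, and $L_{G_1-M}\preceq L_{G-M}$. This
proves \eqref{eq:scheme} and Lemma~\ref{lem:bounded}.

\section{Maintaining a sparsifier}\label{sec:dynamic}

It remains to handle large degrees and widely varying weights. Applying
Lemma~\ref{lem:bounded} to each weight class on the full vertex set would
multiply the size by the number of classes. We contract small sets of
vertices joined by heavy edges, so that the classes use only $O(n)$
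vertices in total.

\begin{lemma}\label{lem:general}
Every graph with $n$ vertices, at most $Dn$ edges, and weights in $[1,W]$
has a repair scheme with accuracy $\eps$ and overhead
$\poly(D,\log(nW),1/\eps)$.
\end{lemma}

\paragraph{Splitting vertices.}
Put $\Delta=2D$. To \emph{split} a vertex that meets $d>\Delta$ edges,
replace it by $\lceil d/\Delta\rceil$ copies and give each copy at most
$\Delta$ of its edges. In a graph with $m$ edges, splitting all such
vertices adds at most $2m/\Delta$ vertices. A repair scheme for the split
graph gives one for the original graph, since we may apply
\eqref{eq:scheme} to functions that agree on all copies of a vertex. After
at most doubling $n$, we may thus assume that every vertex of $G$ meets at
most $\Delta$ edges.

\paragraph{Contracting heavy edges.}
Set
\[
 \delta=\eps/10,\qquad s=1+\lfloor\log_2W\rfloor,\qquad
 z=(\Delta+1)s,\qquad R=12z^2\Delta^2/\delta^2 .
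\]
For $0\le j<s$, \emph{level} $j$ consists of the edges with
$R^j\le w_e<R^{j+1}$. Every edge belongs to a level. Let $G_{\ge j}$ be the
spanning subgraph of edges with weight at least $R^j$, and let $c_j$ be
its number of components.

For each level $j$ we partition the vertices into \emph{groups} that are
connected in $G_{\ge j+2}$. A component of $G_{\ge j+2}$ with fewer than
$s$ vertices is one \emph{small} group. In any other component, take a
rooted spanning tree and repeatedly cut off the subtree of a deepest
vertex whose subtree has at least $s$ vertices. Each piece has at most
$1+\Delta(s-1)$ vertices. If fewer than $s$ vertices remain, join them to
the last piece. The resulting \emph{large} groups have between $s$ and $z$
vertices. Fix a root and a spanning tree in $G_{\ge j+2}$ for every group.

Contract the groups of level $j$ in the graph formed by the edges of
level $j$. Set aside the edges that become loops, discard isolated
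vertices, split vertices as above, and divide the weights by $R^j$. Let
$\widehat G$ be the disjoint union of these graphs over all levels. Its
degrees are at most $\Delta$ and its weights lie in $[1,R]$.

We claim that $\widehat G$ has at most $6n$ vertices. Each of the $s$
levels has at most $n/s$ large groups. A small group that is not discarded
at level $j$ is a component of $G_{\ge j+2}$ that is joined to another such
component in $G_{\ge j}$. There are at most $2(c_{j+2}-c_j)$ of these, and
the sum of this bound over $j$ telescopes to at most $4n$. Finally, $G$
has at most $\Delta n/2$ edges, so splitting adds at most $n$ vertices.

Add isolated vertices so that $\widehat G$ has exactly $6n$ vertices, and
run the scheme of Lemma~\ref{lem:bounded} on it with accuracy $\delta$.
For an edge of level $j$ that appears in $\widehat G$, let $w'_e$ be $R^j$
times the weight maintained by that scheme. The edges set aside as loops
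start with $w'_e=0$.

\paragraph{Releasing edges.}
When an edge of $G$ is marked, consider at each level $j$ the groups
containing its two endpoints, and \emph{release} all edges of level $j$
that meet those groups. To release an edge that appears in $\widehat G$,
mark it there. To release an edge that was set aside, put $w'_e=w_e$.
Every released edge then has $w'_e=w_e$, and every marked edge of $G$ is
released. One mark releases at most $2sz\Delta$ edges, and forming the
groups takes $O(s\Delta n)$ time. The size and time bounds in
Lemma~\ref{lem:general} follow from those in Lemma~\ref{lem:bounded}.

\paragraph{Comparing the energies.}
Fix $f$ and put $\mathcal E=L_{G-M}[f]$. Orient the edges, and for $e=uv$
of level $j$ write
\[
 a_e=f(u)-f(v),\qquad \widehat a_e=f(u^*)-f(v^*),
\]
where $u^*$ and $v^*$ are the roots of the groups of $u$ and $v$ at that
level. Let $\|a\|_w^2=\sum_e w_ea_e^2$, with the sum taken only over
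unreleased edges, and define $\|\cdot\|_{w'}$ in the same way. The error
that we must bound is $\|a\|_{w'}^2-\|a\|_w^2$, and
$\|a\|_w^2\le\mathcal E$.

Apply \eqref{eq:scheme} in $\widehat G$ to the function that takes the
value $R^{j/2}f(u^*)$ on every copy of the level-$j$ group with root $u^*$.
Since $\widehat a_e=0$ on the edges set aside, we obtain
\begin{equation}\label{eq:contracted}
 \bigl|\|\widehat a\|_{w'}^2-\|\widehat a\|_w^2\bigr|
 \le\delta\|\widehat a\|_w^2,
 \qquad\text{and hence}\qquad
 \bigl|\|\widehat a\|_{w'}-\|\widehat a\|_w\bigr|
 \le\delta\|\widehat a\|_w .
\end{equation}
Applying \eqref{eq:scheme} to the indicator of one vertex shows that the
maintained weighted degrees in $\widehat G$ are at most $2\Delta R$. Thus
$w_e+w'_e\le3\Delta R^{j+1}$ for every edge of level $j$.

If an unreleased edge of level $j$ meets a group of that level, then no
edge of the group's spanning tree $\tau$ is marked. For $u$ in this group,
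Cauchy--Schwarz along the path to the root gives
$(f(u)-f(u^*))^2\le z\sum_{e'\in\tau}a_{e'}^2$. A group contains at most
$z\Delta$ edge endpoints, and the trees at one level are disjoint. Therefore
\[
 \sum_{\substack{e\text{ unreleased}\\ \text{of level }j}}
 (a_e-\widehat a_e)^2
 \le2z^2\Delta\sum_{\substack{e'\notin M\\ w_{e'}\ge R^{j+2}}}a_{e'}^2 .
\]
Multiply by $3\Delta R^{j+1}$ and sum over $j$. For a fixed $e'$, the
powers $R^{j+1}$ with $R^{j+2}\le w_{e'}$ sum to at most $2w_{e'}/R$. By the
choice of $R$,
\begin{equation}\label{eq:rounding}
 \|a-\widehat a\|_w^2+\|a-\widehat a\|_{w'}^2
 \le\frac{12z^2\Delta^2}{R}\,\mathcal E=\delta^2\mathcal E .
\end{equation}
In particular $\|\widehat a\|_w\le2\sqrt{\mathcal E}$. The triangle
inequality, \eqref{eq:contracted}, and \eqref{eq:rounding} now give
$\bigl|\|a\|_{w'}-\|a\|_w\bigr|\le4\delta\sqrt{\mathcal E}$. Consequently
\[
 \bigl|\|a\|_{w'}^2-\|a\|_w^2\bigr|
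 \le4\delta(2+4\delta)\,\mathcal E\le\eps\mathcal E .
\]
This is \eqref{eq:scheme} for $G$, and Lemma~\ref{lem:general} follows.

\paragraph{Proof of Theorem~\ref{thm:sparse}.}
Let $Q$ be the overhead in Lemma~\ref{lem:general}, and run
Algorithm~\ref{alg:dynamic}. An edge that is deleted and inserted again is
treated as a new edge.

\begin{algorithm}[htbp]
\caption{Maintaining a sparsifier of a graph with at most $Dn$ edges}
\label{alg:dynamic}
\begin{enumerate}[leftmargin=2.4em,itemsep=2pt,topsep=3pt]
\item At the start, and as the response to every $\lceil n/Q\rceil$-th
update, let $G_0$ be the current graph. Initialize the scheme of
Lemma~\ref{lem:general} on $G_0$ with fresh randomness, and let $H$ consist
of the edges with $w'_e>0$, with these weights.
\item Respond to any other update as follows.
\begin{enumerate}[label=(\alph*),leftmargin=2em,itemsep=2pt,topsep=2pt]
\item If it inserts an edge, or deletes an edge outside $G_0$, make the
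same change to $H$.
\item If it deletes an edge $e$ of $G_0$, mark $e$, copy the changed
weights $w'$ of unmarked edges to $H$, and remove $e$ from $H$ if present.
\end{enumerate}
\end{enumerate}
\end{algorithm}

Marked edges have $w'_e=w_e$, and new edges have the same weight in $G$ and
$H$. Thus $L_H-L_G$ equals the matrix $L_{w'}-L_w$ of the scheme. Since
$L_{G_0-M}\preceq L_G$, inequality \eqref{eq:scheme} gives the spectral
guarantee. Fewer than $n/Q$ updates have occurred since the last rebuild,
so $H$ has at most $O(n/\eps^2)+(Q+1)n/Q=O(n/\eps^2)$ edges.

A rebuild and the updates up to the next one take $O(Qn)$ time. The total
time is therefore $O(Qn+Q^2t)$. Conditional on the entire past, each
initialization succeeds with high probability, and its guarantees then hold
for all subsequent marks. A union bound over the at most $t+1$ rebuilds
proves the theorem against an adaptive adversary.

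\paragraph{Proof of Theorem~\ref{thm:main}.}
We use the following result of Abraham et al.~\cite{ADKKP}. For an update
sequence as in Theorem~\ref{thm:main}, their algorithm explicitly
maintains, with high probability, a reweighted subgraph $G'$ that is a
$(1\pm\eps/3)$-spectral sparsifier of $G$. It has at most $Dn$ edges for
some $D=\poly(\log(nW),1/\eps)$, its weights lie in $[1,n^{O(1)}W]$, and
the total time is $(n+t)\poly(\log(nW),1/\eps)$.

Apply Theorem~\ref{thm:sparse} to $G'$ with accuracy $\eps/3$. After each
update of $G$, pass on the resulting changes to $G'$, treating a change of
weight as a deletion and an insertion. Passing on the deletions first keeps
the number of edges at most $Dn$. The number of changes is bounded by the
time spent maintaining $G'$, so the total time is
$(n+t)\poly(\log(nW),1/\eps)$. If we pass on only net changes, their number
is also at most $n^2t\le\poly(n)$, as Theorem~\ref{thm:sparse} requires.
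The output is a reweighted subgraph of $G$ with $O(n/\eps^2)$ edges. Its
accuracy follows from $(1-\eps/3)^2\ge1-\eps$ and
$(1+\eps/3)^2\le1+\eps$.

\section*{AI methodology}

An AI model developed the results and wrote this paper. The proofs have
not been refereed or formally verified.

\end{document}
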